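\documentclass[11pt,twoside]{article}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Po}{\mathrm P}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\qed}{\quad \textbf{q.e.d.}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}

\title{Conjugations and exotic spheres of bounded degree of symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that there are exotic spheres of arbitrarily large dimension whose degree of symmetry is bounded by an absolute constant. For every $j\ge 5$, at least half of the homotopy spheres of dimension $2^j$ admit no effective smooth action of a torus of rank $6$. Hence every Riemannian metric on them has an isometry group of dimension at most $55$. The reason is that many involutions in an acting torus are forced to be conjugations, and that their fixed point sets inherit this property.
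\end{abstract}

\section{Introduction}

A conjugation, in the sense of Hausmann, Holm and Puppe \cite{HHP}, is an involution which behaves in $\Z_2$-cohomology like complex conjugation on $\C\Po^n$. In particular, the fixed point set has the cohomology of the whole space with all degrees halved. On a $\Z_2$-homology sphere, this just means that the fixed point set has half the dimension.

Throughout, manifolds are closed and smooth, and all actions are smooth.

\bigskip

Conjugations turn up when one looks for simply-connected manifolds with little symmetry, a problem posed by Raymond and Schultz (see \cite{Pu}). Puppe found simply-connected 6-manifolds on which every non-trivial periodic map has to be a conjugation, and Olbermann \cite{Ol} proved that these manifolds do carry conjugations. In those examples a complicated cohomology ring excludes the other symmetries.

Here we consider the opposite situation, in which the manifold is homeomorphic to a sphere and only the smooth structure can obstruct an action. The \emph{degree of symmetry} $N(X)$ of a manifold $X$ is the largest dimension of a compact Lie group acting effectively on $X$. Equivalently, it is the largest dimension of the isometry group of a Riemannian metric on $X$. The standard sphere has $N(S^n)=n(n+1)/2$. How small the degree of symmetry of an exotic sphere can be has been studied since the 1960s. Two classical results are the following.

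\begin{thm}[\cite{Hs}, \cite{LY}]
Let $\Sigma^n$ be an exotic sphere. If $n\ge 40$, then $N(\Sigma)<n^2/8+1$. If $\Sigma$ does not bound a spin manifold, then $N(\Sigma)\le (n+1)/2$.
\end{thm}

Further upper bounds are due to Hsiang and Hsiang \cite{HH69}, to Schultz \cite{Sch74,Sch85}, whose homotopy-theoretic methods also apply to tori, and to Straume \cite{Str}. To our knowledge, all previous bounds grow with the dimension. The recent work on the subject \cite{Qu,BoQ,BaQ} goes in the other direction and constructs actions.

\bigskip

Let $n=2^j$ with $j\ge 4$. We say that a homotopy $n$-sphere is \emph{of Mahowald type} if its framed bordism class is detected by $h_1h_j$ in the Adams spectral sequence. By Mahowald's construction of the elements $\eta_j$ \cite{Ma}, exactly half of the elements of the group $\Theta_n$ of homotopy $n$-spheres are of this type. The definition extends to $\Z_2$-homology spheres, see section \ref{sec:type}. Our first result says that torus actions on these manifolds produce conjugations.

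\begin{thm}\label{cthm}
Let $X$ be a $\Z_2$-homology sphere of Mahowald type and of dimension $2^j$, $j\ge 5$. Let a torus $T$ act effectively on $X$, and let $E=\{t\in T\mid t^2=1\}$.
\begin{enumerate}
\item The elements $t\in E$ for which the codimension of $X^t$ is divisible by $8$ form a subgroup of index at most $2$ in $E$.
\item Every non-trivial element $t$ of this subgroup is a conjugation, and its fixed point set $X^t$ is again of Mahowald type.
\end{enumerate}
\end{thm}

The last assertion allows an induction on the dimension, which leads to the main result.

\begin{thm}\label{mthm}
A $\Z_2$-homology sphere of Mahowald type and of dimension $2^j$, $j\ge 5$, admits no effective action of a torus of rank $6$.
\end{thm}

\begin{cor}\label{mcor}
For every $j\ge 5$, at least half of the elements $\Sigma\in\Theta_{2^j}$ satisfy $N(\Sigma)\le 55$. In particular there are exotic spheres of arbitrarily large dimension on which every Riemannian metric has an isometry group of dimension at most $55$.
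\end{cor}

\begin{remark}
Three ideas in the proof come from earlier work. Restricting the codimensions of fixed point sets in an exotic sphere by means of its framed bordism class is Schultz's approach \cite{Sch74,Sch85}. The relation between this class and the class of the fixed point set of an involution is governed by Mahowald's root invariant \cite{MR}, as shown by Schultz \cite{Sch85} and Stolz \cite{Sto}, see also \cite{BoQ}; we prove the version we need. Finally, Kennard, Wiemeler and Wilking \cite{KWW} use matroids to study the finite isotropy groups of torus representations, and our use of the Fano plane is of the same kind.
\end{remark}

Hsiang and Hsiang \cite{HH68} asked whether every exotic sphere admits an effective circle action (see also \cite{Sch85,BaQ}). We do not answer this question. Nor do we claim that the constants in theorem \ref{mthm} and corollary \ref{mcor} are optimal.

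\section{The cohomotopy class of a torus action}

From now on spectra, stable homotopy groups and $KO$-groups are localized at $2$, and $S$ is the sphere spectrum. Cohomology has coefficients in $\Z_2=\Z/2$ unless we say otherwise, and it is reduced for Thom spaces. The Thom spectrum of a virtual bundle $\alpha$ over $Y$ is denoted by $Y^\alpha$.

\subsection{Review and outline}

Let $A$ be the Steenrod algebra. For a graded $A$-module $M$ and $c\in\Z$ we abbreviate
$$\Ext^s(c,M)=\Ext^s_A(\Sigma^c\Z_2,M),$$
formed with degree-preserving homomorphisms. Thus $\Ext^s(-t,\Z_2)$ is the usual group $\Ext^{s,t}$ in the Adams spectral sequence of the sphere. If $M$ is bounded below and of finite type, then $\Ext^s(c,M)$ is the inverse limit of the finite groups $\Ext^s(c,M/M^{>i})$.

We use the following known results.

\begin{thm}[\cite{Ad}]\label{adams}
The classes $h_i\in\Ext^{1,2^i}$ form a basis of $\Ext^{1,*}$. The products $h_ih_l$ with $i\le l$ and $l\ne i+1$ form a basis of $\Ext^{2,*}$. For $l\ge 3$ the products $h_0^2h_l$ and $h_1^2h_l$ are non-zero. For $l\ge 4$ the class $h_l$ is not a permanent cycle.
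\end{thm}

\begin{thm}[\cite{Ma}; \cite{MT,BMT}]\label{twoline}
The class $h_1h_j$ is a permanent cycle for $j\ge 3$. The class $h_2h_j$ is not a permanent cycle for $j\ge 5$.
\end{thm}

For the second statement see also \cite[Theorem 3.4.3]{Ra}.

Let $P=\Z_2[y,y^{-1}]$ with $\deg y=1$ and $Sq^iy^l=\binom li y^{l+i}$. Let $P_r\subset P$ be the submodule spanned by the $y^l$ with $l\ge r$.

\begin{thm}[\cite{LDMA}]\label{lin}
The inclusion $\Z_2\to P$ of the constants induces isomorphisms $\Ext^{s,-c}\cong \Ext^s(c,P)$ for all $s$ and $c$.
\end{thm}

We write $x\cdot 1$ for the image of $x$ under this isomorphism.

Let $Y$ be a finite spectrum. The terms of the Adams spectral sequence which contribute to $[Y,S]$ are the groups $\Ext^s(-s,H^*Y)$. So a map $f:Y\to S$ of Adams filtration at least $2$ is represented by a permanent cycle in $\Ext^2(-2,H^*Y)$. If $\Ext^0(-1,H^*Y)=0$, this cycle is unique, and it vanishes if and only if $f$ has filtration at least $3$. We call it the \emph{class of $f$}. It is natural in $Y$. If all cells of $Y$ have positive even dimension, then by theorem \ref{adams} every map $Y\to S$ has filtration at least $2$ and a well-defined class.

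\bigskip

The plan is as follows. Given a torus action on $X$, we extend the framed bordism class of $X$ over a Thom space whose base is a skeleton of the classifying space of the torus. We then compare this extension with the bordism class of the fixed point set of an involution. In section \ref{sec:analysis} we study the class of the extension. Theorem \ref{lin} leaves very few candidates, and theorem \ref{twoline} rules out one of them. This gives theorem \ref{cthm}. An argument about weights then shows that a torus of rank $6$ acts with finite kernel on the fixed point set of one of the conjugations, so that we can halve the dimension.

\subsection{Homology spheres of Mahowald type}\label{sec:type}

The fixed point sets we meet may have odd torsion in their homology, so we use framings localized at $2$. A \emph{framing} of a virtual bundle $\alpha$ of rank $0$ over a finite complex $Y$ is a nullhomotopy of the composition $Y\to BO\to BO_{(2)}$. One exists if and only if $\alpha$ vanishes in the (localized) group $KO(Y)$. In that case the homotopy classes of framings form a torsor for $KO^{-1}(Y)$. The $2$-local $J$-homomorphism factors through $BO_{(2)}$ as an infinite loop map. Hence a framing determines a Thom class $Y^\alpha\to S$. These Thom classes are natural, and sums of framings give products of Thom classes.

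Let $X$ be a $\Z_2$-homology sphere of dimension $n=2^j$, $j\ge 4$. The collapse map $X\to S^n$ is a $\Z_{(2)}$-homology equivalence. So $\widetilde{KO}(X)\cong\Z_{(2)}$ is detected by the top Pontrjagin class, which vanishes for $TX$ by the signature theorem. Thus $n-TX$ has a framing, and the Pontrjagin--Thom construction gives an element
$$[X]:S^n\to X^{n-TX}\to S$$
of $\pi_n(S)$. Its class lies in $\Ext^{2,n+2}=\{0,h_1h_j\}$.

Since $KO^{-1}(X)\cong\pi_0(O)\oplus\pi_n(O)$, a different framing changes $[X]$ by a sign and by an element of $J(\pi_n(O))$. As $n\equiv 0\pmod 8$, such an element is the product of $\eta$ with an element of $\pi_{n-1}(S)$. The second factor has filtration at least $2$ by theorem \ref{adams}, so the product has filtration at least $3$. Therefore the class of $[X]$ does not depend on the framing.

\begin{defi}
$X$ is of Mahowald type if the class of $[X]$ is $h_1h_j$.
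\end{defi}

By Smith theory, the fixed point set $F$ of an involution on a $\Z_2$-homology sphere $X$ is a $\Z_2$-homology sphere. If $\dim X=2d$ and $\dim F=d>0$, the involution is a conjugation. Indeed, use a fixed point as base point. The generator of $H^{2d}(X)$ lifts to reduced equivariant cohomology, and by the localization theorem the lift restricts non-trivially to $\tilde H^*(F)[u]$, where $\deg u=1$. For degree reasons the restriction is $u^d$ times the generator of $H^d(F)$. This is the conjugation equation of \cite{HHP}.

\subsection{Framing the Borel construction}\label{sec:borel}

For the rest of the paper $X$ is of Mahowald type and of dimension $n=2^j$ with $j\ge 5$, and $T=(S^1)^k$ acts effectively on $X$.

The Euler characteristic of $X$ is $2$, so $T$ has a fixed point $x_0$. The tangent representation $V$ at $x_0$ is faithful. We choose an invariant complex structure on $V$ and write $V$ as a sum of characters
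$$\chi_1,\dots,\chi_{n/2}\in\Lambda=\Hom(T,S^1),$$
the \emph{weights}. Some weights may be trivial, and together they generate $\Lambda$. Let $\bar\chi_i$ be the image of $\chi_i$ in $\Lambda/2\Lambda=\Hom(E,\Z_2)$. For $t\in E$ let $r(t)$ be the number of $i$ with $\bar\chi_i(t)\ne 0$. The codimension of $X^t$ is $2r(t)$.

For $q\ge 1$ consider the bundle
$$\pi:X_q=(S^{2q+1})^k\times_TX\longrightarrow B_q=(\C\Po^q)^k,$$
with vertical tangent bundle $T^v$. The vector bundle over $B_q$ associated to $V$ is also denoted by $V$. We put
$$\Th_q=B_q^V,\qquad \xi_q=\pi^*V-T^v.$$

\begin{lem}\label{framed}
Assume that $k=1$ or that $\sum_i\bar\chi_i=0$. Then $\xi_q$ has a framing for every $q$.
\end{lem}
\textbf{Proof:}
The complement of an invariant open disk around $x_0$ is $\Z_{(2)}$-acyclic. Collapsing the corresponding subbundle of $X_q$ gives a map $X_q\to\Th_q$. For every $2$-local or rational cohomology theory $h$, this map and $\pi$ induce a splitting
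\begin{equation}\label{split}
h^*(X_q)\cong h^*(B_q)\oplus\tilde h^*(\Th_q).
\end{equation}
In rational cohomology the second component is given by integration over the fiber. The fiber integral of the Hirzebruch class $L(T^v)$ vanishes by the signature theorem for families \cite{At}, because $H^{n/2}(X;\Q)=0$. So $L(T^v)$ is pulled back from $B_q$. Restriction to the section defined by $x_0$ shows that $L(T^v)=\pi^*L(V)$. Thus the rational Pontrjagin classes of $\xi_q$ vanish, and $\xi_q$ is a torsion element of $KO(X_q)$.

The elements $\xi_q$ and the splittings (\ref{split}) are compatible with restriction from $q+1$ to $q$. So it is enough to show that each of the groups $KO(B_q)$ and $\widetilde{KO}(\Th_q)$ is torsion-free for all $q$ of a suitable parity.

Let $C\eta$ be the cone of $\eta$. By Wood's theorem $KO\wedge C\eta\simeq KU$. Hence, if a finite spectrum has a filtration whose quotients are smash products of $C\eta$ with spectra having only even cells, its $KO$-cohomology is torsion-free and concentrated in even degrees. For even $q$ this applies to the smash powers of $\C\Po^q$. So $KO(B_q)$ is torsion-free for even $q$.

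If $\sum\bar\chi_i=0$, then $V$ is a spin bundle of rank divisible by $8$, and $\widetilde{KO}(\Th_q)\cong KO(B_q)$. If $k=1$ and $\sum\bar\chi_i\ne0$, then $Sq^2$ is non-zero on $H^{n+4i}(\Th_q)$ for $0\le 2i<q$. So for odd $q$ the spectrum $\Th_q$ has a filtration whose quotients are even suspensions of $C\eta$.
\qed

\bigskip

A framing of $\xi_q$ gives a map
\begin{equation}\label{deff}
f:\Th_q=B_q^V\stackrel{\pi^!}{\longrightarrow}X_q^{\xi_q}\longrightarrow S,
\end{equation}
the fiberwise Pontrjagin--Thom map followed by the Thom class. Its restriction to the bottom cell is $[X]$. The construction commutes with pulling back the bundle $\pi$.

Let $\Th=\Th_\infty$. For each $q$, the classes of the maps (\ref{deff}) form a non-empty finite subset of $\Ext^2(-2,H^*\Th_q)$. These subsets form an inverse system, so their limit is non-empty. We have shown:

\begin{prop}\label{phi}
Under the assumption of lemma \ref{framed} there is an element $\varphi\in\Ext^2(-2,H^*\Th)$ whose restriction to each $\Th_q$ is the class of a map (\ref{deff}). Its restriction to the bottom cell is $h_1h_j$.
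\end{prop}

\subsection{Comparison with the fixed point set}\label{sec:fixed}

In this section $T=S^1$, and $F$ is the fixed point set of the involution $t=-1$. We assume that $F$ has dimension $d=n/2$. Let $\nu$ be its normal bundle.

Choose an equivariant embedding of $(X,t)$ in a representation $\R^{m'}\oplus\R^m$, where $t$ acts by $+1$ on the first summand and by $-1$ on the second. We may assume that $\ell=m-d>d+1$. The projection $g:X\to\R^m$ vanishes exactly on $F$, and its derivative embeds $\nu$ in the trivial bundle $\R^m$. Let $\mu$ be the orthogonal complement, a bundle of rank $\ell$ over $F$.

For a vector bundle $\beta$ we denote by $e_\beta:Y^\alpha\to Y^{\alpha+\beta}$ the map given by the zero section. Let $R=\R\Po^p$ with $p\le 2q+1$, and let $\lambda$ be the Hopf line bundle. Under $R\subset\R\Po^{2q+1}\to\C\Po^q$ the bundle $V$ pulls back to $d+d\lambda$. So a map $f$ as in (\ref{deff}) gives a map
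$$f':R^{d-\ell\lambda}\stackrel{e_{m\lambda}}{\longrightarrow}R^{d+d\lambda}\longrightarrow\Th_q\stackrel f\longrightarrow S.$$
The next lemma is a form of the Conner--Floyd fixed point formula.

\begin{lem}\label{fixed}
Given $p$, let $q$ be sufficiently large. Then for every framing of $\xi_q$ there is a framing of $d-TF$ such that $f'$ factors through $[F]:S^d\to S$.
\end{lem}
\textbf{Proof:}
The pullback of $X_q$ to $R$ is $Y=S^p\times_{\Z_2}X$. It contains $Z=R\times F$ with normal bundle $\nu\otimes\lambda$. The restriction of $\xi_q$ to $Z$ is
$$\xi|_Z=(d-TF)+(\mu-\ell)\otimes\lambda .$$

The map $e_{m\lambda}$ commutes with the Pontrjagin--Thom map of $Y\to R$, so we may apply it over $Y$ instead of $R$. Over $Y$, the map $g$ defines a section of $m\lambda$ which vanishes exactly on $Z$. We deform the zero section into larger and larger multiples of this section. This shows that $e_{m\lambda}$ is homotopic to
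$$Y^\alpha\longrightarrow Z^{\alpha+\nu\otimes\lambda}\stackrel{e_{\mu\otimes\lambda}}{\longrightarrow}Z^{\alpha+m\lambda}\longrightarrow Y^{\alpha+m\lambda},$$
where the first map is the collapse onto a tubular neighbourhood of $Z$. Therefore $f'$ is the composition
\begin{equation}\label{excess}
R^{d-\ell\lambda}\longrightarrow Z^{(d-TF)-\ell\lambda}\stackrel{e_{\mu\otimes\lambda}}{\longrightarrow}Z^{(d-TF)+(\mu-\ell)\otimes\lambda}\longrightarrow S.
\end{equation}
Here the first map is the Pontrjagin--Thom map of the projection $Z\to R$, and the last one is the Thom class of the given framing.

Since $F$ is a $\Z_2$-homology sphere of dimension $2^{j-1}$, there is a framing $\phi$ of $d-TF$. Since $n-TX$ has a framing, there is also a framing $\psi$ of $\mu-\ell=d-\nu$. Over $\R\Po^{2q+1}\times F$ the given framing differs from $\phi+\psi\otimes\lambda$ by an element of $KO^{-1}(\R\Po^{2q+1}\times F)$. We apply the Atiyah--Segal completion theorem \cite{AS}, which is an isomorphism of pro-groups, to the trivial $\Z_2$-action on $F$. It shows that for $q$ large compared to $p$, the image of this group in $KO^{-1}(Z)$ consists of the elements $a+b\lambda$ with $a,b\in KO^{-1}(F)$. So after changing $\phi$ and $\psi$ we may assume that the given framing agrees with $\phi+\psi\otimes\lambda$ over $Z$.

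Now the last map of (\ref{excess}) is the product of the Thom classes of $\phi$ and of $\psi\otimes\lambda$. The composition of the second Thom class with $e_{\mu\otimes\lambda}$ is a map
$$e(\mu,\psi):F_+\wedge R^{-\ell\lambda}\to S.$$
It is a characteristic class of the pair $(\mu,\psi)$. Such pairs are classified by the homotopy fiber $K$ of $BO(\ell)\to BO_{(2)}$, so $e(\mu,\psi)$ factors through $K_+\wedge R^{-\ell\lambda}$. The space $K$ is simply-connected, and $\pi_i(K)$ is an odd torsion group for $i<\ell$. Hence $\tilde H_i(K;\Z_{(2)})=0$ for $i<\ell$. As $\dim F<\ell-1$, the map of $2$-local spectra $F_+\to K_+$ agrees with the one induced by a constant map.

We may therefore compute $e(\mu,\psi)$ as if $\mu$ were the trivial bundle with its standard framing. Then (\ref{excess}) becomes the smash product of $[F]:S^d\to S$, formed with the framing $\phi$, and the map $R^{-\ell\lambda}\to R_+\to S$.
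\qed

\section{Analysis of the cohomotopy class}\label{sec:analysis}

\subsection{Halving the degrees}

For an $A$-module $M$ let $DM$ be its double. It has $(DM)^{2i}=M^i$, it vanishes in odd degrees, and $Sq^{2i}$ acts on $DM$ as $Sq^i$ acts on $M$. The functor $D$ is exact, so it induces maps on $\Ext$-groups. They preserve products and send $h_i$ to $h_{i+1}$.

Identify $\Lambda/2\Lambda$ with the linear forms in $H^*(BE)=\Z_2[y_1,\dots,y_k]$. Let $M=\Z_2[y_1,\dots,y_k]\cdot U$, where $U$ has degree $0$ and
$$Sq\,U=\prod_i(1+\bar\chi_i)\,U=(1+w_1+w_2+\dots)\,U.$$
Then $H^*\Th=\Sigma^nDM$, so that $\Ext^2(-2,H^*\Th)=\Ext^2(-2-2^j,DM)$.

\begin{lem}\label{half}
The map $D:\Ext^2(-1-2^{j-1},M)\to\Ext^2(-2,H^*\Th)$ is surjective.
\end{lem}
\textbf{Proof:}
Let $\mathcal E\subset A$ be the exterior algebra on the Milnor primitives. The quotient $A/\!/\mathcal E$ is the double of $A$, and $D$ is the edge map of the Cartan--Eilenberg spectral sequence
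$$\Ext^a_{A/\!/\mathcal E}\big(\Sigma^{-2}\Tor_b^{\mathcal E}(\Z_2,\Z_2),H^*\Th\big)\Longrightarrow\Ext^{a+b}(-2,H^*\Th).$$
We show that the terms with $(a,b)=(1,1)$ and $(0,2)$ vanish.

The dual of $\Tor_b$ is the space of polynomials of degree $b$ in variables $q_0,q_1,\dots$, where $q_i$ has internal degree $2^{i+1}-1$. So $\Tor_1$ is concentrated in odd degrees, and the first term vanishes.

The coaction is $q_i\mapsto\sum_{l\le i}\zeta_{i-l}^{2^{l}}\otimes q_l$, where $\zeta_0=1$ and $\zeta_1,\zeta_2,\dots$ are polynomial generators of the dual of $A/\!/\mathcal E$. Setting $q_0=1$ and $q_l=0$ for $l>0$, we see that a primitive polynomial $\Pi$ satisfies $\Pi(1,\zeta_1,\zeta_2,\dots)=\Pi(1,0,0,\dots)$. So $q_0^2$ is the only non-zero primitive quadratic form. Dually, $\Sigma^{-2}\Tor_2$ is generated by one element of degree $0$. Since $H^0\Th=0$, the second term vanishes.
\qed

\bigskip

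We choose $\bar\varphi\in\Ext^2(-1-2^{j-1},M)$ with $D\bar\varphi=\varphi$, where $\varphi$ is as in proposition \ref{phi}. Its image under the projection $M\to M^0=\Z_2$ is $h_0h_{j-1}$.

\subsection{The bottom cells}

\begin{lem}\label{bottom}
Assume that $k=1$ or that $\sum_i\bar\chi_i=0$.
\begin{enumerate}
\item We have $w_1=0$. Hence $M/M^{>1}$ is the sum of $\Z_2$ and $k$ copies of $\Sigma\Z_2$.
\item The image of $\bar\varphi$ in $\Ext^2(-1-2^{j-1},M/M^{>1})$ is $(h_0h_{j-1},0,\dots,0)$.
\item The polynomial $w_2$ is the square of a linear form.
\end{enumerate}
\end{lem}
\textbf{Proof:}
Let $C_*$ be a minimal free resolution of $\Z_2$, and represent $\bar\varphi$ by a cocycle $C_2\to M$ which lowers degrees by $2^{j-1}+1$. It vanishes on the submodule $C_2'$ spanned by the generators of degree at most $2^{j-1}$. In degrees $2^{j-1}+1$ to $2^{j-1}+3$ the module $C_2$ has exactly two generators $g_0$ and $g_1$, dual to $h_0h_{j-1}$ and $h_1h_{j-1}$. We have $\bar\varphi(g_0)=U$ and $\bar\varphi(g_1)=vU$ for a linear form $v$.

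1. Since $h_0\cdot h_0h_{j-1}\ne0$, some element of $C_3$ has boundary $Sq^1g_0$ modulo $C_2'$. So $w_1U=Sq^1U=0$.

2. By the first part, $Sq^2$ vanishes on $H^n\Th$. So the $(n+2)$-skeleton of $\Th$ is the wedge of $S^n$ and $k$ copies of $S^{n+2}$. The restriction of $\varphi$ to the $i$th copy is $D(h_1h_{j-1})=h_2h_j$, multiplied by the coefficient of $y_i$ in $v$. This restriction is the class of a map, hence a permanent cycle. So $v=0$ by theorem \ref{twoline}.

3. Since $h_1\cdot h_1h_{j-1}\ne0$, some element of $C_3$ has boundary $\theta g_0+Sq^2g_1$ modulo $C_2'$, where $\theta\in A$ has degree $3$. To find $\theta$, let $I$ be the augmentation ideal of $A$, and consider the class of the extension $I\to A\to\Z_2$. Its image with coefficients in $I/I^{>2}=\Sigma\Z_2\oplus\Sigma^2\Z_2$ is $(h_0,h_1)$. So its product with $h_{j-1}$ is represented by a cocycle $C_2\to I$ which vanishes on $C_2'$ and sends $g_0$ to $Sq^1$ and $g_1$ to $Sq^2$. It follows that $\theta Sq^1=Sq^2Sq^2=Sq^3Sq^1$. Therefore $\theta$ is $Sq^3$ or $Sq^3+Sq^2Sq^1$.

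Applying $\bar\varphi$ to the same boundary and using the first two parts, we get
$$0=Sq^3U=Sq^1(w_2U)=(Sq^1w_2)U.$$
A quadratic form which is annihilated by $Sq^1$ has no mixed terms, so it is a square.
\qed

\subsection{The groups $\Ext^2(c,P_r)$}

For a circle action with $r$ odd weights we have $M=\Sigma^{-r}P_r$. This section is pure algebra. We fix integers
$$a\ge3,\qquad 0<r\le2^a,\qquad r\equiv0\pmod 4,\qquad c=r-1-2^a.$$
As $r$ is even, $P_r/P_{r+2}=\Sigma^r\Z_2\oplus\Sigma^{r+1}\Z_2$. So every element of $\Ext^2(c,P_r)$ has an image in
$$\Ext^{2,2^a+1}\oplus\Ext^{2,2^a+2}=\{0,h_0h_a\}\oplus\{0,h_1h_a\}.$$
We call this image its \emph{leading pair}.

\begin{lem}\label{kernel}
An element of the kernel of $\Ext^2(c,P_r)\to\Ext^2(c,P)$ has leading pair $(0,0)$ or $(h_0h_a,h_1h_a)$.
\end{lem}
\textbf{Proof:}
The kernel is the image of the connecting map $\delta:\Ext^1(c,P/P_r)\to\Ext^2(c,P_r)$. An element of the source is an $A$-module obtained from $P/P_r$ by adjoining a class $\iota$ of degree $c$. It is determined by the coefficients $z_i\in\Z_2$ in
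$$Sq^i\iota=z_i\,y^{c+i},\qquad 1\le i\le2^a.$$
Since $c\equiv3\pmod4$ we have $Sq^2y^c=y^{c+2}$. Replacing $\iota$ by $\iota+y^c$ if necessary, we may assume that $z_2=0$. If $c=-1$, we may also add the image of $h_0\cdot1\in\Ext^1(-1,P)$. This changes only $z_1$, and it does not affect the image under $\delta$. So if $c=-1$ we may assume in addition that $z_1=0$.

We make two observations. Let $2\le b\le a$.

(i) Suppose that $z_2=z_4=\dots=z_{2^{b-1}}=0$, and that $z_1=0$ or $2^b$ divides $c+1$. Then $z_i=0$ for $1<i<2^b$. Indeed, the operations $Sq^{2^l}$ generate $A$, and all operations of positive degree less than $2^b$ annihilate $Sq^1\iota=z_1y^{c+1}$.

(ii) Suppose that $b<a$ and that $z_i=0$ for $1<i<2^b$. We apply the Adem relation
$$Sq^2Sq^{2^b-1}=Sq^1Sq^{2^b}+Sq^{2^b}Sq^1$$
to $\iota$. Since $c+2^b$ is odd, we obtain $z_{2^b}=z_1\binom{c+1}{2^b}$.

Assume that $z_1=1$. Then $c\ne-1$, so $c+1=r-2^a$ is an odd multiple of $2^e$ with $2\le e<a$. Using (i) and (ii) alternately, we find that $z_i=0$ for $1<i<2^e$ and that $z_{2^e}=1$. Since $c+2^e\equiv-1\pmod{2^{e+1}}$, it follows that
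$$Sq^{2^e}Sq^{2^e}\iota=y^{c+2^{e+1}},$$
which is non-zero in $P/P_r$ because $e<a$. On the other hand, the Adem relations express $Sq^{2^e}Sq^{2^e}$ as a sum of terms $Sq^{2^{e+1}-i}Sq^i$ with $1\le i\le2^{e-1}$. The terms with $i>1$ annihilate $\iota$ since $z_i=0$. The term with $i=1$ annihilates $\iota$ since $c+1$ is even and $2^{e+1}-1$ is odd. This is a contradiction.

So $z_1=0$, and (i) and (ii) show that $z_i=0$ for all $i<2^a$. Thus our extension is zero or equal to the product of $h_a$ with $y^{r-1}\in\Ext^0(r-1,P/P_r)$. Its image under $\delta$ is zero or $h_a\,\delta(y^{r-1})$. Since $r-1\equiv3\pmod4$, we have $Sq^1y^{r-1}=y^r$ and $Sq^2y^{r-1}=y^{r+1}$ in $P$. So the image of $\delta(y^{r-1})$ with coefficients in $P_r/P_{r+2}$ is $(h_0,h_1)$.
\qed

\begin{prop}\label{pin}
Suppose that $\omega\in\Ext^2(c,P_r)$ has leading pair $(h_0h_a,0)$. Then $r=2^{a-1}$, and the image of $\omega$ in $\Ext^2(c,P)$ is $h_0h_{a-1}\cdot1$.
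\end{prop}
\textbf{Proof:}
By lemma \ref{kernel}, the image of $\omega$ in $\Ext^2(c,P)\cong\Ext^{2,-c}$ is non-zero. As $c$ is odd, theorem \ref{adams} shows that $-c=1+2^b$ for some $b\ge2$, and that the image is $h_0h_b\cdot1$. Then $r=2^a-2^b$, and so $b<a$. We have to show that $b=a-1$.

We have $Sq\,y^{-2^b}=y^{-2^b}+1+y^{2^b}+y^{2\cdot 2^b}+\dots$. So $y^{-2^b}$, $1$ and $P_{2^b}$ span a submodule of $P$. It is an extension of $\Sigma^{-2^b}\Z_2$ by $\Z_2\oplus P_{2^b}$. Its class has the form $(h_b,\rho)$ with $\rho\in\Ext^1(-2^b,P_{2^b})$, and the image of $\rho$ with coefficients in $P_{2^b}/P_{2^b+2}$ is $(h_{b+1},0)$. The extension splits after pushing forward to $P$, so $\rho$ maps to $h_b\cdot1$ in $\Ext^1(-2^b,P)$. Consequently $h_0\rho\in\Ext^2(c,P_{2^b})$ has leading pair $(h_0h_{b+1},0)$, and it has the same image as $\omega$ in $\Ext^2(c,P)$.

Suppose that $b<a-1$. Then $r\ge3\cdot2^b$, so the image $\omega'$ of $\omega$ in $\Ext^2(c,P_{2^b})$ has leading pair $(0,0)$. The element $h_0\rho+\omega'$ then has leading pair $(h_0h_{b+1},0)$ and maps to zero in $\Ext^2(c,P)$. This contradicts lemma \ref{kernel}, applied with $(b+1,2^b)$ in place of $(a,r)$; note that $c=2^b-1-2^{b+1}$.
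\qed

\subsection{Proof of theorem \ref{cthm}}

Viewed as functions on $E$, the polynomials $w_1$ and $w_2$ are given by
$$w_1(t)=r(t),\qquad w_2(t)=\binom{r(t)}2\pmod 2.$$
Every $t\in E$ lies in a circle subgroup of $T$. The first part of lemma \ref{bottom}, applied to this circle, shows that $r(t)$ is even. Hence $\sum\bar\chi_i=0$, and the lemma applies to $T$ itself. By its third part, $w_2$ is an additive function on $E$. Its kernel consists of the $t$ with $r(t)\equiv0\pmod4$. This proves the first assertion.

\bigskip

Let $t\ne1$ be such an element, and put $r=r(t)$ and $F=X^t$. Since $V$ is faithful, $0<r\le 2^{j-1}$. We replace $T$ by a circle containing $t$. Then $M=\Sigma^{-r}P_r$, and $\bar\varphi$ is an element of $\Ext^2(c,P_r)$ with $c=r-1-2^{j-1}$. By the second part of lemma \ref{bottom} its leading pair is $(h_0h_{j-1},0)$. Proposition \ref{pin} with $a=j-1$ shows that $r=2^{j-2}$. So $F$ has dimension $d=2^{j-1}$, and $t$ is a conjugation.

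It remains to show that $F$ is of Mahowald type. We use the notation of section \ref{sec:fixed}. In cohomology, the map $(\R\Po^\infty)^{d-\ell\lambda}\to\Th$ induces
$$\Sigma^dDP_r\longrightarrow\Sigma^dP_{-\ell},\qquad y^i\mapsto y^{2i}.$$
The same formula defines a homomorphism $DP\to P$ which sends $1$ to $1$. By proposition \ref{pin}, the image of $\bar\varphi$ in $\Ext^2(c,P)$ is $h_0h_{j-2}\cdot1$. So the image of $\varphi=D\bar\varphi$ in $\Ext^2(-2,\Sigma^dP)$ is $h_1h_{j-1}\cdot1$, which is non-zero by theorem \ref{lin}. In particular the image of $\varphi$ in $\Ext^2(-2,\Sigma^dP_{-\ell})$ is non-zero.

Choose $p$ so large that the image of $\varphi$ in $\Ext^2(-2,H^*R^{d-\ell\lambda})$ is still non-zero, where $R=\R\Po^p$. For large $p$ we also have $\Ext^0(-1,H^*R^{d-\ell\lambda})=0$, because $Sq^1y^{-1-d}\ne0$. Now choose $q$ as in lemma \ref{fixed}, and choose a framing of $\xi_q$ for which the class of $f$ is the restriction of $\varphi$. Then $f'$ has non-zero class, so its Adams filtration is exactly $2$. By lemma \ref{fixed} the map $f'$ factors through $[F]$. Hence $[F]$ cannot have filtration $3$ or more, and its class is $h_1h_{j-1}$. This proves theorem \ref{cthm}.

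\subsection{Proof of theorem \ref{mthm}}

Suppose that the theorem is false, and let $j\ge5$ be minimal such that a torus $T$ of rank $6$ acts effectively on some $X$ of Mahowald type and of dimension $2^j$.

By theorem \ref{cthm} there is a subgroup $G\cong\Z_2^5$ of $E\cong\Z_2^6$ all of whose non-trivial elements are conjugations with fixed point sets of Mahowald type. The character of the complex representation $V$ vanishes on these elements. So the restriction of $V$ to $G$ is a multiple of the regular representation. This has two consequences. First, $32$ divides $\dim_\C V=2^{j-1}$, so that $j\ge6$. Second, every character of $G$ is the restriction of a weight.

Let $t\in G$ be non-trivial. The torus $T$ acts on $X^t$, which is of Mahowald type and of dimension $2^{j-1}\ge32$. By the minimality of $j$ the kernel of this action is infinite. So there is a circle subgroup which acts trivially on $X^t$. It corresponds to a primitive vector
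$$\gamma_t\in\Hom(\Lambda,\Z)$$
which annihilates every weight that is trivial on $t$. We will see that seven of these vectors form an impossible configuration.

\bigskip

Let $\epsilon\in\Hom(E,\Z_2)$ be the element with kernel $G$. We claim that there are three weights $\chi,\chi',\chi''$, not necessarily distinct, with
\begin{equation}\label{three}
\bar\chi+\bar\chi'+\bar\chi''=\epsilon .
\end{equation}
Given two weights $\chi$ and $\chi'$, there is a weight $\chi''$ such that the left hand side vanishes on $G$, and so equals $0$ or $\epsilon$. If the claim were false, the set of all $\bar\chi_i$ would therefore be closed under addition. As it generates $\Hom(E,\Z_2)$, it would contain $\epsilon$. But then $\epsilon+\epsilon+\epsilon=\epsilon$ would be a solution of (\ref{three}). This proves the claim.

Choose a subgroup $G_0\cong\Z_2^3$ of $G$ on which $\chi$ and $\chi'$ are trivial. Then $\chi''$ is trivial on $G_0$ as well. For a subgroup $H\subset G_0$, let $\Lambda_H\subset\Lambda$ be generated by the weights which are trivial on $H$. The image of $\Lambda_H$ in $\Hom(E,\Z_2)$ contains $\epsilon$ by (\ref{three}), and it restricts onto $\Hom(G/H,\Z_2)$. So this image is all of $\Hom(E/H,\Z_2)$. In particular
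\begin{equation}\label{rank}
\rk\Lambda_H\ge6-\dim_{\Z_2}H.
\end{equation}

Let $t\in G_0$ be non-trivial. The reduction of $\gamma_t$ modulo $2$ is a non-trivial element of $\Hom(\Lambda,\Z_2)=E$. It is annihilated by $\Hom(E/\langle t\rangle,\Z_2)$, because $\gamma_t$ vanishes on $\Lambda_{\langle t\rangle}$. So it equals $t$. Hence elements of $G_0$ which are independent over $\Z_2$ give vectors $\gamma_t$ which are independent over $\Q$. On the other hand, if $H=\{1,t,t',tt'\}$ has order $4$, then $\gamma_t$, $\gamma_{t'}$ and $\gamma_{tt'}$ all vanish on $\Lambda_H$. By (\ref{rank}) they are dependent over $\Q$.

Thus the seven vectors $\gamma_t$ realize the Fano plane over $\Q$, which is impossible. We recall the reason. Let $t_1,t_2,t_3$ be a basis of $G_0$. All seven vectors lie in the span of $\gamma_{t_1},\gamma_{t_2},\gamma_{t_3}$. We choose coordinates on this span in which these three vectors lie on the axes and $\gamma_{t_1t_2t_3}=(1,1,1)$. The vector $\gamma_{t_1t_2}$ lies in the plane of $\gamma_{t_1}$ and $\gamma_{t_2}$, and in the plane of $\gamma_{t_3}$ and $\gamma_{t_1t_2t_3}$. So it is a non-zero multiple of $(1,1,0)$. In the same way $\gamma_{t_1t_3}$ and $\gamma_{t_2t_3}$ are non-zero multiples of $(1,0,1)$ and $(0,1,1)$. These three vectors are independent over $\Q$, although $t_1t_2\cdot t_1t_3=t_2t_3$. This contradiction proves theorem \ref{mthm}.

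\bigskip

We end with the proof of corollary \ref{mcor}. Let $n=2^j$. Since $n$ is divisible by $4$, every framed $n$-manifold is framed bordant to a homotopy sphere \cite{KM}. Together with theorem \ref{twoline}, this shows that the homomorphism $\Theta_n\to\Ext^{2,n+2}=\Z_2$ which sends $\Sigma$ to the class of $[\Sigma]$ is surjective. So half of the elements of $\Theta_n$ are of Mahowald type.

By theorem \ref{mthm}, a compact Lie group acting effectively on one of them has rank at most $5$. The circle and the simple groups of rank at most $5$ have dimension at most $11$ times their rank, with the single exception of $F_4$. The product of $F_4$ with a group of rank $1$ has dimension at most $52+3$. So in all cases the dimension is at most $55$. The statement about metrics follows because the isometry group of a closed Riemannian manifold is a compact Lie group acting smoothly.

\end{document}
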